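# Contractions Cannot Give Optimal Cut Sparsifiers

Claude

*Autonomous unpublished manuscript*

## Abstract

*A cut-sparsifier for a graph with $k$ terminals is a graph on the terminals alone that approximates every minimum cut between two sets of terminals. The standard construction averages contractions of the graph, and achieves quality $O(\log k/\log\log k)$. Naor recently proved, by a different route, that quality $O(\sqrt{\log k})$ is always achievable. This left open whether contractions can do as well: the best lower bound for them was the $\Omega(\sqrt{\log k})$ of Charikar, Leighton, Li and Moitra.*

*We prove that they cannot. We give explicit graphs on which every distribution on contractions has quality $(\log k)^{1-o(1)}$. This determines the exponent, and shows that restricting to contractions essentially squares the worst-case quality. Equivalently, the relaxation of the $0$-extension problem has integrality gap $(\log k)^{1-o(1)}$ even when the fractional solution is an $\ell_1$ metric. More generally, we obtain a gap of $(\log k)^{1/r-o(1)}$ in $\ell_r$ for every $1\le r\le 2$.*

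*The obstruction is topological. From Reed–Muller codes over a Galois ring we build a subset of $\ell_1$ in which short loops have $2$-adic winding numbers. A cheap contraction would have to preserve these numbers at one scale after another, and so could not collapse even the shortest edges.*

## 1 Introduction

### 1.1 Background

Let $G=(V,E)$ be a capacitated graph with a set $K\subset V$ of $k$ terminals. Moitra [M] asked for a graph $H$ on the vertex set $K$ in which each cut $(U,K-U)$ is at least the minimum cut of $G$ separating $U$ from $K-U$, and at most $\alpha$ times as large. Such an $H$ is a *cut-sparsifier of quality $\alpha$*. It lets one solve a cut problem on $k$ vertices instead of $|V|$, at a loss of $\alpha$.

The natural way to remove the non-terminals is to contract each of them into a terminal, and then average over several such contractions. This achieves quality $O(\log k/\log\log k)$ [M], by duality with the rounding algorithm of [FHRT] for the $0$-extension problem. The same quality can be achieved in polynomial time [CLLM, EGKRTT, MM].

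For arbitrary cut-sparsifiers the exponent is now known. Charikar, Leighton, Li and Moitra [CLLM] proved a lower bound of $\Omega(\log^{1/4}k)$, and Makarychev and Makarychev [MM] proved $\Omega(\sqrt{\log k}/\log\log k)$. Naor [N], building on [MM, CNR], proved an upper bound of $O(\sqrt{\log k})$. His proof goes through Lipschitz extension and does not produce contractions.

For contractions, [CLLM] proved a lower bound of $\Omega(\sqrt{\log k})$, and observed that it might be the truth. To our knowledge neither this bound nor the upper bound of [M] has been improved since. We consider three questions:

1. How good is the best distribution on contractions, in the worst case?
2. How much is lost by insisting on contractions?
3. Is a fractional solution of the $0$-extension problem easier to round when it lies in $\ell_1$?

### 1.2 Near-Logarithmic Lower Bounds and Separations

Logarithms are in base $2$. Our main result answers the first question up to a lower-order factor.

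**Theorem 1.** *For every sufficiently large $k$ there is a graph with $k$ terminals on which every cut-sparsifier obtained from a distribution on contractions has quality at least*
$$\frac{\log k}{2^{13(\log\log k)^{2/3}}}=(\log k)^{1-o(1)}.$$

So the analysis in [M] is essentially tight for contractions. In particular, the theorem applies to convex combinations of minors, as studied in [EGKRTT].

That contractions can be suboptimal was shown in [CLLM], by a factor of $\Omega\big((\log\log\log k)^2/\log\log\log\log k\big)$ on one family of graphs. Theorem 1 and Naor's bound give a polynomial separation, and one between the two worst-case guarantees.

**Theorem 2.** *For every sufficiently large $k$ there is a graph with $k$ terminals on which the best distribution on contractions is worse than the best cut-sparsifier by a factor of at least $(\log k)^{1/2-o(1)}$.*

### 1.3 Integrality Gaps in $\ell_1$ and $\ell_r$

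By the duality in [CLLM], the best quality achievable by contractions equals the integrality gap of the $0$-extension relaxation restricted to $\ell_1$ metrics, which is called there the *Cut-Cut Relaxation*. So Theorem 1 is the case $r=1$ of the following result.

**Theorem 3.** *Let $1\le r\le2$. For every sufficiently large $k$ there is a graph $G=(V,E)$ with $k$ terminals, and a semi-metric on $V$ realized in $\ell_r$, such that every $0$-extension costs at least*
$$\frac{(\log k)^{1/r}}{2^{13(\log\log k)^{2/3}}}$$
*times the cost of the semi-metric.*

For $r=2$ this matches, up to the lower-order factor, the $O(\sqrt{\log k})$ bound of Lee and Naor [LN] for Euclidean metrics.

More is known for general metrics. Schwartz and Tur [ST] raised the $\Omega(\sqrt{\log k})$ gap of [CKR] to $\Omega(\log^{2/3}k)$, and Chen and Zhu [CZ] recently gave almost tight hardness of approximation for $0$-extension. A gap for general metrics says nothing about cut-sparsifiers, and the instances of [ST] are built from expanders, which do not embed in $\ell_1$.

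### 1.4 Our Techniques

As in [JLS, CKR, CLLM], we take a graph and hang a terminal off each of its vertices. As in [ST], the graph has edges of different lengths; we use a growing number of scales. A cheap contraction $f$ must do three things:

- move each vertex only a little, measured at the coarsest scale;
- avoid stretching the edges of any scale too much;
- collapse almost all edges of the finest scale.

We need to show that these requirements are incompatible. On an expander one could argue that the displacement $f(x)-x$ is nearly constant, since it varies slowly along edges. This fails in $\ell_1$, where the coordinates themselves vary slowly. At every scale but the coarsest, a cheap map can move points far. So we need an invariant that survives such deformations.

We use a winding number. Our vertex set is an abelian group, and it contains short loops $\gamma$ whose winding number in a ring of characteristic $2^N$ is $-1$. The loop $2^n\gamma$ is made of edges of the $n$-th scale, and is homotopic to $\gamma$ traversed $2^n$ times. The first requirement forces $f$ to preserve the winding number of $\gamma$ modulo $2$. The second lets us double the loop and gain one more binary digit at each scale. In the end the image of $2^{N-1}\gamma$ has non-zero winding number, which contradicts the third.

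The main difficulty is that $f$ is only well-behaved on average. We therefore use many winding numbers, one for each point $p$ of a large set. A short step spoils only a few of them, and each single edge of a loop around $p$ is independent of $p$. So with good probability nothing goes wrong anywhere on the loop.

The algebra behind this is borrowed from coding theory. We use local decoding along random lines [BF], the two-dimensional grid from low-degree testing [RS], error-locator polynomials [WB], a dimension count in the spirit of [NW], and division by the polynomials defining a grid [A]. A connection between local testing and $\ell_1$ embeddings of Cayley graphs appears in [GVZ].

## 2 Preliminaries

### 2.1 Cut Sparsifiers

Let $c$ be the capacity function of $G$. For $W\subset V$, let $h(W)$ be the capacity of the cut $(W,V-W)$. For $U\subset K$, let $h_K(U)=\min\{h(W): W\cap K=U\}$.

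**Definition 1.** A graph $H$ on $K$, with cut function $h'$, is a *cut-sparsifier of quality $\alpha$* if $h_K(U)\le h'(U)\le\alpha\,h_K(U)$ for all $U\subset K$.

### 2.2 $0$-Extensions

**Definition 2.** A *$0$-extension*, or *contraction*, is a map $f:V\to K$ that fixes every terminal. The graph $G_f$ on $K$ is obtained by replacing each edge $(u,v)$ of $G$ by an edge $(f(u),f(v))$ of the same capacity.

For a semi-metric $\sigma$ on $V$, write
$$\mathrm{cost}(\sigma)=\sum_{(u,v)\in E}c(u,v)\,\sigma(u,v),\qquad \mathrm{cost}(f,\sigma)=\sum_{(u,v)\in E}c(u,v)\,\sigma(f(u),f(v)).$$
Let $\Delta_W$ be the cut metric of $W$. An $\ell_1$ semi-metric is a non-negative combination of cut metrics. The indicator that two points lie in different parts of a partition is one example: it is half the sum of the cut metrics of the parts.

We need only the easy direction of the duality in [CLLM].

**Lemma 1.** *Suppose $H=\sum_f\mu(f)G_f$ has quality $\alpha$, where $\mu$ is a distribution on $0$-extensions. Then for every $\ell_1$ semi-metric $\sigma$ on $V$, some $0$-extension $f$ has $\mathrm{cost}(f,\sigma)\le\alpha\,\mathrm{cost}(\sigma)$.*

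*Proof.* Write $\sigma=\sum_W\delta(W)\Delta_W$. Then
$$\mathbb E_{f\sim\mu}\,\mathrm{cost}(f,\sigma)=\sum_W\delta(W)\,h'(W\cap K)\le\alpha\sum_W\delta(W)\,h(W)=\alpha\,\mathrm{cost}(\sigma).\qquad\square$$

## 3 The Construction

Fix a sufficiently large integer $N$, and set
$$q=2^{N^2},\qquad m=q^N,\qquad a=\Big\lfloor\frac{q}{6N^2\,2^N}\Big\rfloor,\qquad b=N^2a,\qquad d=5b.$$
Let $\mathbb F$ be the field with $q$ elements, and let $\Omega=\mathbb F^N$, so that $|\Omega|=m$. Fix a set $P_1\subset\mathbb F$ of size $a$, and let $P=P_1^N$. For large $N$ we have $q/a\le 4^N$, and hence
$$|P|\ge m/q^2.\tag{1}$$

### 3.1 Polynomials over a Galois Ring

Let $R$ be the Galois ring of characteristic $2^N$ with $R/2R=\mathbb F$, and let $x\mapsto[x]$ be the Teichmüller lift from $\mathbb F$ to $R$. Appendix A recalls these objects and proves the three lemmas below.

A *polynomial* is an element $\Phi$ of $R[X_1,\dots,X_N]$, and its degree is its total degree. We evaluate it at $z\in\Omega$ by $\Phi(z)=\Phi([z_1],\dots,[z_N])$. For $v:\Omega\to R$ we write
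$$\langle\Phi,v\rangle=\sum_{z\in\Omega}\Phi(z)v(z),$$
and $e_z:\Omega\to R$ denotes the indicator of $z$.

Let $g(X)=\prod_{\pi\in P_1}(X-[\pi])$ and $g_j=g(X_j)$. Thus $g_j(z)$ is zero if $z_j\in P_1$, and is a unit otherwise. For $p\in P$, let $Q_p$ be the product of Lagrange polynomials that equals $1$ at $p$ and $0$ on the rest of $P$. Its degree is at most $Na\le b$.

**Lemma 2 (line sums).** *If $\deg\Phi+\deg\Psi\le d+a$, then for all $\alpha,\beta,\alpha',\beta'\in\Omega$,*
$$\sum_{t\in\mathbb F}\Phi(\alpha+t\beta)\,\Psi(\alpha'+t\beta')=0.$$

**Lemma 3 (division).** *A polynomial $\Phi$ that vanishes on $P$ can be written as $\sum_{j=1}^Ng_j\Phi_j$, with $\deg\Phi_j\le\deg\Phi$ for all $j$.*

**Lemma 4 (locators).** *Let $T\subset\Omega$. For all but at most $|T|$ points $p\in P$, there is a polynomial $Z$ of degree at most $b$ that vanishes on $T$ and has $Z(p)=1$.*

### 3.2 The Group and Its Metric

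**Definition 3.** Let $y=(y_1,\dots,y_N)$ be a tuple of functions $y_j:\Omega\to R$. A function $v:\Omega\to R$ is a *witness* for $y$ if
$$\langle\Phi,y_j\rangle=\langle g_j\Phi,v\rangle\qquad\text{for all }j\text{ and all }\Phi\text{ of degree at most }d.\tag{2}$$
Let $A$ be the set of tuples that have a witness.

Condition (2) is linear, so $A$ is a group under addition. Since $|R|=2^{N^3}$,
$$\log|A|\le N^4m.\tag{3}$$

For $1\le n\le N$ define the nested sets
$$\mathrm{supp}_n(y)=\{z\in\Omega:\ y_j(z)\notin2^nR\text{ for some }j\},$$
and put
$$\|y\|=\frac1m\sum_{n=1}^Nq^{-n}\,|\mathrm{supp}_n(y)|.$$
The function $\|x-x'\|$ is an $\ell_1$ metric on $A$. Indeed, for each $z$ and $n$, the condition $z\in\mathrm{supp}_n(x-x')$ says that $x$ and $x'$ lie in different parts of a partition of $A$.

### 3.3 Short Loops

Fix $p\in P$, and choose $u,u',u''\in\Omega$ independently and uniformly. For $t,\lambda\in\mathbb F$ let
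$$z_t=p+tu,\qquad z_{t,\lambda}=z_t+\lambda(u'+tu'').$$
We define three kinds of tuples.

- For $t\ne0$, the *point step* is $\big(g_1(z_t)e_{z_t},\dots,g_N(z_t)e_{z_t}\big)$.
- For $1\le j\le N$ and $t\neq0$, the *row step* has $j$-th entry $-g_j(z_t)\sum_{\lambda\in\mathbb F}e_{z_{t,\lambda}}$, and all other entries zero.
- For $1\le j\le N$ and $\lambda\neq0$, the *column step* has $j$-th entry $\sum_{t\in\mathbb F}g_j(z_t)e_{z_{t,\lambda}}$, and all other entries zero.

List these as $s_1,\dots,s_w$, in an order that depends only on their indices. Here $w=(2N+1)(q-1)<q^2$. We call this sequence the *random loop around $p$*.

**Lemma 5.**

1. *Each $s_i$ lies in $A$ and is supported on at most $q$ points of $\Omega$. The point step with index $t$ has witness $e_{z_t}$. Row and column steps have witness $0$.*
2. *$s_1+\dots+s_w=0$.*
3. *For each $i$, the distribution of $s_i$ does not depend on $p$.*

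*Proof.* (1) The claim for point steps is immediate from (2). The point $z_{t,\lambda}$ is an affine function of $\lambda$ for fixed $t$, and an affine function of $t$ for fixed $\lambda$. So by Lemma 2, the entries of row and column steps are orthogonal to every polynomial of degree at most $d$.

(2) Consider the $j$-th entries. Since $g_j(z_0)=g_j(p)=0$, we may include $t=0$ in every sum. The row steps then add up to $-\sum_{t,\lambda}g_j(z_t)e_{z_{t,\lambda}}$. The point steps cancel the terms with $\lambda=0$, and the column steps cancel the rest.

(3) For $t\ne0$ the pair $(z_t,\,u'+tu'')$ is uniform on $\Omega^2$, and it determines the point step and the row steps with index $t$.

For $\lambda\ne0$, write $z_{t,\lambda}=\alpha+t\beta$ with $\alpha=p+\lambda u'$ and $\beta=u+\lambda u''$. The pair $(\alpha,\beta)$ is uniform on $\Omega^2$ and independent of $u$. If $u_j=0$, which happens with probability $1/q$, the column step with indices $j,\lambda$ is zero. Otherwise substitute $\tau=p_j+tu_j$. The $j$-th entry becomes $\sum_{\tau\in\mathbb F}g([\tau])\,e_{\alpha'+\tau\beta'}$, where $(\alpha',\beta')$ is a bijective image of $(\alpha,\beta)$, and so is uniform. $\square$

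Let $\mathcal D$ be the distribution of $s_i$ for a uniformly random index $i$. By Lemma 5 it does not depend on $p$.

If $s$ is in the support of $\mathcal D$, then $\mathrm{supp}_{n'}(2^ns)$ is empty for $n'\le n$, and has at most $q$ points otherwise. Hence
$$\|2^ns\|\le\frac{2q^{-n}}m\qquad(0\le n<N).\tag{4}$$

### 3.4 The Graph

Fix $r\in[1,2]$. For each $x\in A$, the graph $G$ has a non-terminal $x$ and a terminal $t_x$. Its edges are as follows; we discard self-loops and merge parallel edges.

- Each $x$ is joined to $t_x$ by a *pendant edge* of capacity $1/|A|$.
- For each $0\le n<N$ and all $x,s\in A$, the vertices $x$ and $x+2^ns$ are joined by a *level-$n$ edge* of capacity $q^{(n+1)/r}\,\mathcal D(s)/|A|$.

Place both $x$ and $t_x$ at the position $x\in A$. Let $\sigma$ be the distance between positions, plus $\frac1m\sum_{x}\Delta_{\{t_x\}}$. This is an $\ell_1$ semi-metric on $V$, and
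$$\sigma(x,x')=\|x-x'\|,\qquad\sigma(x,t_x)=\frac1m,\qquad\sigma(t_x,t_{x'})=\|x-x'\|+\frac2m\quad(x\ne x').$$
If $\sigma=\sum_W\delta(W)\Delta_W$, then the map $v\mapsto\big(\delta(W)^{1/r}\mathbf 1_W(v)\big)_W$ realizes $\sigma^{1/r}$ in $\ell_r$.

**Claim 1.** $\mathrm{cost}(\sigma^{1/r})\le3Nq\,m^{-1/r}$.

*Proof.* By (4), each level contributes at most $(2q/m)^{1/r}$. The pendant edges contribute $m^{-1/r}$. $\square$

## 4 Winding Numbers

Throughout this section we fix $p\in P$.

### 4.1 A Family of Linear Functionals

Let $Z$ be a polynomial of degree at most $4b$ with $Z(p)=1$. For $y\in A$ with witness $v$, define
$$\omega_Z(y)=\langle Q_p(1-Z),\,v\rangle .$$
The polynomial $Q_p(1-Z)$ vanishes on $P$ and has degree at most $d$. By Lemma 3 it equals $\sum_jg_j\Phi_j$ with $\deg\Phi_j\le d$. So (2) gives $\omega_Z(y)=\sum_j\langle\Phi_j,y_j\rangle$. Thus $\omega_Z(y)$ does not depend on the witness, and $\omega_Z:A\to R$ is additive.

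The next lemma says that once $Z$ vanishes on the support of $y$, further factors do not matter.

**Lemma 6.** *Suppose $Z(p)=Z'(p)=1$ and $\deg Z+\deg Z'\le4b$. If $Z$ vanishes on $\mathrm{supp}_n(y)$, then*
$$\omega_{ZZ'}(y)\equiv\omega_Z(y)\pmod{2^n}.$$

*Proof.* By Lemma 3, write $Q_p(1-Z')=\sum_jg_j\Phi_j$ with $\deg\Phi_j\le b+\deg Z'$. Then $\deg(Z\Phi_j)\le d$, so (2) gives
$$\omega_{ZZ'}(y)-\omega_Z(y)=\langle Z\,Q_p(1-Z'),\,v\rangle=\sum_j\langle Z\Phi_j,\,y_j\rangle .$$
At each point of $\Omega$, either $Z$ vanishes or every $y_j$ lies in $2^nR$. So the right-hand side lies in $2^nR$. $\square$

### 4.2 Clear Steps

**Definition 4.** An element $y\in A$ is *$n$-clear* if some polynomial $Z$ of degree at most $b$ vanishes on $\mathrm{supp}_n(y)$ and has $Z(p)=1$. In that case let
$$\omega^n(y)=\omega_Z(y)\bmod 2^n\ \in\ R/2^nR.$$

This is well defined. If $Z$ and $Z'$ both qualify, then Lemma 6 gives $\omega_Z(y)\equiv\omega_{ZZ'}(y)\equiv\omega_{Z'}(y)$ modulo $2^n$.

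We record three immediate consequences of the definition.

- If $y$ is $n$-clear then so is $-y$, and $\omega^n(-y)=-\omega^n(y)$.
- If $y$ is $(n+1)$-clear then it is $n$-clear, and $\omega^{n+1}(y)$ reduces to $\omega^n(y)$ modulo $2^n$.
- The element $0$ is $n$-clear, and $\omega^n(0)=0$.

We think of the sum of $\omega^n$ over the steps of a closed walk as its winding number around $p$. Triangles and quadrilaterals do not wind.

**Lemma 7.** *If at most four $n$-clear elements sum to zero, then their values under $\omega^n$ sum to zero.*

*Proof.* Choose a polynomial as in Definition 4 for each element, and let $Z$ be the product of these polynomials. By Lemma 6, $\omega^n$ agrees with $\omega_Z$ modulo $2^n$ on each of the elements. The map $\omega_Z$ is additive. $\square$

The loop around $p$, in contrast, does wind.

**Lemma 8.** *If $u\neq0$ and every $s_i$ is $1$-clear, then $\sum_{i=1}^w\omega^1(s_i)\equiv-1\pmod 2$.*

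*Proof.* Row and column steps have witness $0$, so they contribute nothing.

Consider the point step $s$ with index $t\neq0$, and let $Z$ be as in Definition 4. Then $\omega_Z(s)=Q_p(z_t)(1-Z(z_t))$. We claim that this equals $Q_p(z_t)$. If $z_t\notin P$, then some $g_j(z_t)$ is a unit, so $z_t\in\mathrm{supp}_1(s)$ and $Z(z_t)=0$. If $z_t\in P$, then $Q_p(z_t)=0$, because $z_t\ne p$.

Finally, Lemma 2 gives $\sum_{t\ne0}Q_p(p+tu)=-Q_p(p)=-1$. $\square$

### 4.3 Passing from One Scale to the Next

Fix a map $f:A\to A$, a point $x\in A$, and an outcome $s_1,\dots,s_w$ of the loop around $p$. Let $S_i=s_1+\dots+s_i$, so that $S_0=S_w=0$.

For $0\le n<N$, $1\le i\le w$ and $0\le j\le w$, define
$$Y^n_{i,j}=f\big(x+2^n(S_i+S_j)\big)-f\big(x+2^n(S_{i-1}+S_j)\big).$$
This is the change in $f$ along a level-$n$ edge with step $2^ns_i$. The elements $Y^n_{1,0},\dots,Y^n_{w,0}$ are the steps of the image under $f$ of the loop scaled by $2^n$.

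**Lemma 9.** *Suppose that*

- *(a) $u\ne0$, and every $s_i$ is $1$-clear;*
- *(b) every displacement $f(x+S_i)-(x+S_i)$ is $1$-clear;*
- *(c) every $Y^n_{i,j}$ is $\min(n+2,N)$-clear.*

*Then $Y^{N-1}_{i,0}\neq0$ for some $i$.*

*Proof.* We show by induction on $n=0,\dots,N-1$ that
$$\sum_{i=1}^w\omega^{n+1}(Y^n_{i,0})\equiv-2^n\pmod{2^{n+1}}.\tag{5}$$
The case $n=N-1$ proves the lemma, since $2^{N-1}\neq0$ in $R$.

*Base case.* Let $D_i=f(x+S_i)-(x+S_i)$. Then $Y^0_{i,0}=s_i+D_i-D_{i-1}$, and all four elements are $1$-clear. By Lemma 7,
$$\omega^1(Y^0_{i,0})=\omega^1(s_i)+\omega^1(D_i)-\omega^1(D_{i-1}).$$
Sum over $i$. Since $D_w=D_0$, Lemma 8 gives (5) for $n=0$.

*Inductive step.* Let $n\le N-2$. Consider the triangular grid $\{(i,j):0\le j\le i\le w\}$, and place at $(i,j)$ the element $f\big(x+2^n(S_i+S_j)\big)$. These elements change as follows:

- from $(i-1,j)$ to $(i,j)$, by $Y^n_{i,j}$;
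- from $(i,j-1)$ to $(i,j)$, by $Y^n_{j,i}$;
- from $(i-1,i-1)$ to $(i,i)$, by $Y^{n+1}_{i,0}$.

By (c), all of these changes are $(n+2)$-clear. The grid is tiled by unit squares, together with unit triangles along the diagonal. By Lemma 7, the sum of $\omega^{n+2}$ around each tile is zero.

Adding over the tiles, the sum along the diagonal equals the sum along the side $j=0$ plus the sum along the side $i=w$. Because $S_w=0$, we have $Y^n_{j,w}=Y^n_{j,0}$, so these two sides have the same sum. Therefore
$$\sum_{i=1}^w\omega^{n+2}(Y^{n+1}_{i,0})=2\sum_{i=1}^w\omega^{n+2}(Y^n_{i,0}).$$
By induction, the sum on the right is $-2^n$ modulo $2^{n+1}$. Twice this sum is then $-2^{n+1}$ modulo $2^{n+2}$, which is (5) for $n+1$. $\square$

## 5 Lower Bounds for Contractions

### 5.1 Every Map Is Expensive Somewhere

Let $f:A\to A$ be any map. With $x$ uniform in $A$ and $s\sim\mathcal D$ independent, define
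$$\begin{aligned}
\mathrm{move}(f)&=\mathbb E\min\big(1,\ \|f(x)-x\|\big),\\
\mathrm{stretch}_n(f)&=\mathbb E\min\big(1,\ q^{n+1}\|f(x+2^ns)-f(x)\|\big),\\
\mathrm{split}(f)&=\Pr\big[f(x+2^{N-1}s)\neq f(x)\big].
\end{aligned}$$

**Lemma 10.** *For every $f:A\to A$,*
$$\mathrm{move}(f)+\sum_{n=0}^{N-1}\mathrm{stretch}_n(f)+\mathrm{split}(f)\ \ge\ \frac1{2q^7}.$$

*Proof.* Choose $p\in P$ uniformly, then the random loop around $p$, and independently a uniform $x\in A$.

Suppose $y\in A$ is a random element that is independent of $p$. By Lemma 4 and (1),
$$\Pr[y\text{ is not }n\text{-clear}]\le\mathbb E\min\Big(1,\frac{|\mathrm{supp}_n(y)|}{|P|}\Big)\le\mathbb E\min\big(1,\ q^{n+2}\|y\|\big).\tag{6}$$

We will apply (6) to each element in Lemma 9 separately, so we check that each is independent of $p$.

- For $s_i$, this is Lemma 5(3).
- Let $\xi\in A$ be any function of $p$ and the loop. Then $x+\xi$ is uniform and independent of $p$ and the loop. So each displacement in (b) is independent of $p$, and is distributed as $f(x)-x$.
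- For the same reason, the pair $(x+\xi,s_i)$ is independent of $p$. So $Y^n_{i,j}$ is independent of $p$, and is distributed as $f(x+2^ns_i)-f(x)$.

Now we take union bounds. Recall that $w+1\le q^2$, and that $\mathcal D$ is the average of the distributions of the $s_i$.

- Condition (a) fails with probability at most $1/m+wq/|P|\le(1+q^5)/m\le1/2$.
- Condition (b) fails with probability at most $wq^3\,\mathrm{move}(f)$.
- Condition (c) fails with probability at most $w(w+1)\,q^3\sum_n\mathrm{stretch}_n(f)$.
- Some $Y^{N-1}_{i,0}$ is non-zero with probability at most $w\,\mathrm{split}(f)$.

By Lemma 9, at least one of these four events always occurs. Hence the last three bounds add up to at least $1/2$. Each of their coefficients is at most $q^7$. $\square$

### 5.2 The Integrality Gap

**Lemma 11.** *Every $0$-extension $f$ of the graph in Section 3.4 has $\mathrm{cost}(f,\sigma^{1/r})\ge1/(4q^7)$.*

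*Proof.* Regard $f$ as a map from $A$ to $A$, by writing $f(x)=x'$ when $x$ is contracted into $t_{x'}$. We use the inequality $\min(1,\zeta)\le\zeta^{1/r}$ for $\zeta\ge0$.

The pendant edges cost at least $\mathbb E\|f(x)-x\|^{1/r}\ge\mathrm{move}(f)$. The level-$n$ edges cost at least
$$q^{(n+1)/r}\,\mathbb E\|f(x+2^ns)-f(x)\|^{1/r}\ \ge\ \mathrm{stretch}_n(f).$$
The level-$(N-1)$ edges have total capacity $m^{1/r}$, counting the discarded self-loops. Distinct terminals are at distance at least $m^{-1/r}$. So these edges also cost at least $\mathrm{split}(f)$.

We have counted each edge at most twice, so the claim follows from Lemma 10. $\square$

**Theorem 3 (restated).** *Let $1\le r\le2$. For every sufficiently large $k$ there is a graph with $k$ terminals, and a semi-metric realized in $\ell_r$, whose integrality gap is at least $(\log k)^{1/r}\,2^{-13(\log\log k)^{2/3}}$.*

*Proof.* Let $N$ be the largest integer with $N^42^{N^3}\le\log k$. Recall that $m=2^{N^3}$. By (3), the graph of Section 3.4 has at most $k$ terminals.

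Add isolated terminals until there are exactly $k$, each at distance zero from one fixed original terminal. This does not change the cost of the semi-metric, or the minimum cost of a $0$-extension.

By Claim 1 and Lemma 11, the gap for $\sigma^{1/r}$ is at least
$$\frac{m^{1/r}}{12Nq^8}\ \ge\ \frac{m^{1/r}}{q^9}.$$
By the maximality of $N$, we have $\log k<(N+1)^42^{(N+1)^3}\le mq^4$. So the gap is at least $(\log k)^{1/r}/q^{13}$. Finally $N^3\le\log\log k$, which gives $q=2^{N^2}\le2^{(\log\log k)^{2/3}}$. $\square$

### 5.3 Consequences for Cut Sparsifiers

**Theorem 1 (restated).** *For every sufficiently large $k$ there is a graph with $k$ terminals on which every distribution on contractions has quality at least $\log k\cdot 2^{-13(\log\log k)^{2/3}}$.*

*Proof.* Apply Lemma 1 to the instance of Theorem 3 with $r=1$. $\square$

**Theorem 2 (restated).** *On the same graphs, the best distribution on contractions is worse than the best cut-sparsifier by a factor of at least $(\log k)^{1/2-o(1)}$.*

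*Proof.* Naor [N] proved that every capacitated graph with $k$ terminals has a cut-sparsifier of quality $O(\sqrt{\log k})$, in the sense of Definition 1. Combine this with Theorem 1. $\square$

Our bounds determine the exponent for contractions, but not the exact order. It remains open whether $\Theta(\log k/\log\log k)$ is the truth. The factor we lose comes from the length of the loops, the density of $P$, and the ratio between consecutive scales.

## Appendix A: Galois Rings

We use the following standard facts; see [W].

**Fact.** *There is a commutative ring $R$ of characteristic $2^N$, with $|R|=q^N$ and $R/2R=\mathbb F$, such that:*

1. *an element of $R$ is a unit if and only if it is non-zero modulo $2$;*
2. *there is a multiplicative map $[\cdot]:\mathbb F\to R$ with $[0]=0$, $[1]=1$ and $[x]\equiv x\pmod2$.*

In particular, $[x]-[x']$ is a unit whenever $x\ne x'$. So Lagrange interpolation works on any set of lifted points.

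*Proof of Lemma 2.* Let $\nu=2^{N-1}$. If $\xi\equiv\xi'\pmod{2^i}$ with $i\ge1$, then $\xi^2\equiv\xi'^2\pmod{2^{i+1}}$. Hence $\xi\equiv\xi'\pmod 2$ implies $\xi^\nu=\xi'^\nu$.

The map $x\mapsto x^\nu$ is an automorphism of $\mathbb F$. So for $\alpha,\beta,t\in\mathbb F$, the element $[\alpha^{1/\nu}]+[\beta^{1/\nu}][t^{1/\nu}]$ is congruent modulo $2$ to $[(\alpha+t\beta)^{1/\nu}]$. Raising both to the power $\nu$ gives
$$[\alpha+t\beta]=\big([\alpha^{1/\nu}]+[\beta^{1/\nu}]\,[t^{1/\nu}]\big)^\nu .$$
The summand in Lemma 2 is therefore a polynomial in $[t^{1/\nu}]$, of degree at most
$$\nu(d+a)\le2^{N-1}\cdot6N^2a\le q/2<q-1.$$

Since $t^{1/\nu}$ ranges over $\mathbb F$, it remains to show that $\sum_{t\in\mathbb F}[t]^i=0$ for $0\le i<q-1$. For $i=0$ the sum is $q$, which is zero in $R$. For $i>0$, choose a non-zero $\tau\in\mathbb F$ with $\tau^i\ne1$. The sum is unchanged when multiplied by $[\tau]^i$, and $[\tau]^i-1$ is a unit. So the sum is zero. $\square$

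*Proof of Lemma 3.* Divide $\Phi$ successively by the monic polynomials $g(X_1),\dots,g(X_N)$. This never increases the total degree. It gives $\Phi=\sum_jg_j\Phi_j+\Psi$, where $\Psi$ has degree less than $a$ in each variable. The remainder $\Psi$ vanishes on $P=P_1^N$. Interpolating one variable at a time shows that $\Psi=0$. $\square$

*Proof of Lemma 4.* Let $\mathcal V$ be the space of polynomials over $\mathbb F$ of degree less than $a$ in each variable. The evaluations at the points of $P$ are linearly independent functionals on $\mathcal V$. So at most $|T|$ of them lie in the span of the evaluations at the points of $T$.

For every other $p\in P$, some $\bar Z\in\mathcal V$ vanishes on $T$ and not at $p$. Lift its coefficients to get a polynomial $\tilde Z$ over $R$ of the same degree. Then $\tilde Z(p)$ is a unit, and $\tilde Z(z)\in2R$ for all $z\in T$. The polynomial
$$Z=\big(\tilde Z/\tilde Z(p)\big)^N$$
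equals $1$ at $p$, vanishes on $T$, and has degree at most $N^2a=b$. $\square$
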